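\documentclass[pra,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\per}{\operatorname{per}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Nn}{\mathcal{N}}
\begin{document}

\title{Existence of the Bose glass for an interacting one-dimensional
Bose gas in a quasiperiodic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the exact ground state of one-dimensional bosons with contact
repulsion $g$. From a resolvent inequality for the many-body Green function
we derive bounds on the correlation function and the superfluid density in a
bounded external potential. For a bichromatic potential of large amplitude
$V$ we use them to prove that a Bose glass exists. For every
$g\ge e^{-c\sqrt V}$, and for all chemical potentials in a window of width
$1.8V$ except a set of measure $e^{-c\sqrt V}$, correlations decay
exponentially, the superfluid density vanishes, and the compressibility is
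positive. For arbitrary $V$ and $g>0$ we bound the decay rate in terms of the
one-particle Lyapunov exponent. An insulator of positive density exists
whenever this exponent is positive at the bottom of the spectrum. No
Bogoliubov or tight-binding approximation is made.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Repulsive bosons in a disordered potential are expected to form a Bose glass
\cite{giamarchi,fisher}. This phase has exponentially decaying correlations
and no superfluid density, but unlike a Mott insulator it is compressible.
Many experiments that look for it use quasiperiodic optical potentials
\cite{fallani,derrico,yu}.

For a one-dimensional quasiperiodic potential the evidence for the glass is
mainly numerical. The tight-binding limit was studied in
Refs.~\cite{roux,deng}. Cetoli and Lundh \cite{cetoli} treated two lattices of
equal depth in the continuum with Bogoliubov theory, as Fontanesi
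\emph{et al.} \cite{fontanesi} had done for a random potential. On rings of up
to 377 periods they found a loss of algebraic order and a loss of
superfluidity, at somewhat different couplings. Yao, Giamarchi and
Sanchez-Palencia \cite{yao} later found a Bose glass in this type of potential
by quantum Monte Carlo. It appears above the amplitude at which one particle
localizes, and it is interleaved with Mott lobes that become dense at strong
coupling.

Proofs are known in limiting cases. Seiringer and Warzel \cite{seiringer}
established decay of correlations and absence of superfluidity for the
disordered gas at $g=\infty$, where it maps onto free fermions. K\"onenberg
\emph{et al.} \cite{konenberg} showed that random scatterers can suppress
superfluidity in a Gross-Pitaevskii scaling limit. Mastropietro
\cite{mastropietro} proved ground-state localization and a vanishing Drude
weight for weakly interacting lattice fermions in a strong quasiperiodic
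potential. We know of no earlier proof of a Bose glass in the continuum gas at
fixed finite $g$ and positive density.

Here we give such a proof for the Hamiltonian of Ref.~\cite{cetoli}. For deep
lattices we establish all three properties of the glass, from exponentially
weak to arbitrarily strong coupling. For lattices of any depth we show that
one-particle localization at the bottom of the spectrum leads to an insulator
of positive density at every $g>0$. In both cases a small set of chemical
potentials is left out.

Our main tool is an inequality of Simon-Lieb type \cite{simonlieb}. It comes
from exchanging edges between two dimer configurations, a classical device
\cite{heilmann}. A recent preprint \cite{dimer} proves Simon-Lieb inequalities
for dimers in this way and transfers them to the quantum XY model, and we
claim no novelty for the combinatorial step. We need a two-sided form for
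soft-core bosons, with estimates that survive the continuum limit, so we
derive it in full. The passage from small to large scales follows the idea of
multiscale analysis \cite{frohlich}. Excluding a small set of energies by
counting levels has a one-particle precedent in Ref.~\cite{shamis}. Our
treatment of the compressibility is inspired by one-particle proofs that a
quasiperiodic spectrum has positive measure \cite{bourgain}.

Section~\ref{sec:corr} bounds the correlation function in a general potential,
and Sec.~\ref{sec:sf} does the same for the superfluid density.
Section~\ref{sec:glass} states and proves the two theorems on the
quasiperiodic potential. Section~\ref{sec:concl} discusses what remains open.

\section{Correlation function}\label{sec:corr}

With $\hbar=m=1$ the Hamiltonian is
\begin{equation}
H=\int_\Lambda dx\,\Big[\psi^\dagger h\,\psi+\frac g2\,\psi^{\dagger2}\psi^2\Big],
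\qquad h=-\tfrac12\partial_x^2+U(x),\qquad g>0 .
\end{equation}
Here $\Lambda$ is a ring or an interval with hard walls, and $U$ is bounded
and piecewise continuous. We choose the unit of length so that $|U|\le1/2$ and
the chemical potential obeys $|\mu|\le1/2$. Intervals have integer endpoints
and rings have integer length. The letters $C$ and $c$ denote positive
absolute constants that may change from line to line, and $\nu=1+1/g$. The
$N$-particle ground state is unique and positive, with energy $E_N$.

\emph{Density and steps.} Let $\Psi$ be the ground state for an $N$ that
minimizes $E_N-\mu N$, where for the moment any $\mu\le2$ is allowed. Let
$n_\Lambda(x)$ be its density and
$e(x)=\frac12\langle\partial\psi^\dagger\partial\psi\rangle
+\frac g2\langle\psi^{\dagger2}\psi^2\rangle$. Multiply the Schr\"odinger
equation by $f(x_1)\Psi$, with $f=e^{-|x-x_0|}$, and integrate. The energy of
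the other $N-1$ particles is at least $E_{N-1}\ge E_N-\mu$. Using $|f'|\le f$
and $|n_\Lambda'|\le n_\Lambda+\langle\partial\psi^\dagger\partial\psi\rangle$,
we get $\int fe\le6\int fn_\Lambda$.

For the opposite bound, note that two bosons with coupling $1/l$ in a Neumann
cell of length $l$ have energy $2c/l^2$, by scaling. Sharing the kinetic
energy of $k$ bosons equally among their pairs gives them energy at least
$ck/l^2$ once $(k-1)g\ge1/l$. Hence
\begin{equation}\label{cell}
\int_{\rm cell}e\ \ge\ \frac{c}{l^2}\Big(\int_{\rm cell}n_\Lambda-1-\frac1{gl}\Big).
\end{equation}
With $1/l$ a large fixed integer, the two bounds give
$\int f(n_\Lambda+e)\le C\nu$. Since $|n_\Lambda'|\le n_\Lambda+2e$,
\begin{equation}\label{dens}
n_\Lambda(x)\le C\nu .
\end{equation}

Let $\hat E_N$ be the convex envelope of $E_N$ on $0\le N\le C\nu|\Lambda|$.
We call the numbers $\mu_N=\hat E_N-\hat E_{N-1}$ the \emph{steps} of
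$\Lambda$. If $\mu$ is not a step, the minimizing particle number $N_\Lambda$
is unique and equals the number of steps below $\mu$. Because $E_N\ge NE_1$,
the first step is the lowest level of $h$. Define
\begin{equation}
\Delta_\Lambda=\min\big(1,\min_N|\mu-\mu_N|\big),\qquad
\delta_I=\min_{I'\subset I}\Delta_{I'} ,
\end{equation}
where $I$ and $I'$ are intervals. Adding or removing a particle raises
$H-\mu N$ by at least $\Delta_\Lambda$. In Secs.~\ref{sec:corr} and
\ref{sec:sf} we assume that all these numbers are positive.

\emph{Green function.} It is convenient to use a grid of spacing $a$, with
$1/a$ an integer and $\psi(x)=b_x/\sqrt a$. Then
\begin{equation}
H-\mu N=-\sum_{x,y}t_{xy}b_x^\dagger b_y+\frac g{2a}\sum_xb_x^{\dagger2}b_x^2 ,
\end{equation}
where $-t$ is the finite-difference form of $h-\mu$. We always let $a\to0$ at
fixed $\Lambda$ and $\mu$. This limit is standard. After multilinear
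interpolation the energy controls the $H^1$ norm, and both the embedding in
$L^2$ and the restriction to $x_i=x_j$ are compact, so eigenvalues and
eigenspaces converge at each $N$. Equation~(\ref{cell}) also holds on the
grid, so only finitely many $N$ compete. For small $a$ the ground state
therefore has the same $N$, its density is uniformly close to the continuum
one, and changing $N$ by one costs at least $\Delta_\Lambda/2$. Bounds that
hold for all small $a$ carry over to the continuum.

Let $\K$ be $H-\mu N$ minus its lowest eigenvalue, and put
\begin{equation}
G_\Lambda(x,y;\tau)=
\begin{cases}
\langle\psi(x)e^{-\tau\K}\psi^\dagger(y)\rangle,&\tau>0,\\
\langle\psi^\dagger(y)e^{\tau\K}\psi(x)\rangle,&\tau\le0 .
\end{cases}
\end{equation}
The correlation function is the value at $\tau=0$. We have
\begin{equation}\label{apriori}
0\le G_\Lambda(x,y;\tau)\le C\nu\,e^{-\Delta_\Lambda|\tau|/2}
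\qquad\text{unless } |x-y|<1 \text{ and } 0<\tau<1 .
\end{equation}
For $\tau\le0$ this follows from Eq.~(\ref{dens}) and the Schwarz inequality.
For $0<\tau\le1$, drop the interactions of the added particle in the
Feynman-Kac formula. With $k_\tau=e^{-\tau(h-\mu)}$ this gives
$G_\Lambda\le k_\tau(x,y)+\int dz\,k_\tau(z,y)\langle\psi^\dagger(z)\psi(x)\rangle$,
which is at most $C\nu$ if $|x-y|\ge1$ or $\tau=1$. For $\tau>1$, use the
Schwarz inequality and the bound at $\tau=1$.

\emph{Resolvent inequality.} Let $A$ and $W$ be square matrices with
nonnegative entries, with permanent $\per A>0$, and let $A'=A+W$. Write
$A^{ij}$ for $A$ without row $i$ and column $j$. Put
$\G_{ji}=\per A^{ij}/\per A$, and define $\G'$ from $A'$ in the same way. Then
\begin{equation}\label{perm}
|\G'_{ji}-\G_{ji}|\le\sum_{k,l}\G_{jk}W_{kl}\G'_{li}.
\end{equation}

To prove this, view each permanent as a sum over matchings of rows to columns,
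in which $A$ and $W$ supply separate edges. A term of $\per A'^{ij}\per A$
consists of a matching $m'$ that misses row $i$ and column $j$, and a perfect
matching $m$ made of $A$ edges. Start at column $j$ and follow edges of $m$
and $m'$ alternately. The path ends at row $i$. If it has no $W$ edge,
exchange its edges between $m$ and $m'$, which gives a term of
$\per A^{ij}\per A'$. Otherwise, let its first $W$ edge join row $k$ to column
$l$. Remove this edge and exchange those before it, which gives a term of
$\per A^{kj}\,W_{kl}\per A'^{il}$. The weight is unchanged. The operation is
injective, because the exchanged path is the component of its starting point
in the union of the two new matchings. This bounds $\G'-\G$ from above. The
same operation on the terms of $\per A^{ij}\per A'$, started at row $i$,
bounds it from below.

If $W$ has the single entry $W_{kl}\to0$, with $k\ne i$ and $l\ne j$,
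Eq.~(\ref{perm}) becomes
\begin{equation}\label{perm4}
\Big|\frac{\per A^{ik,jl}}{\per A}-\G_{ji}\G_{lk}\Big|\le\G_{jk}\G_{li},
\end{equation}
where rows $i,k$ and columns $j,l$ have been deleted.

The Bose gas at inverse temperature $\beta$ is a limit of such permanents.
Divide imaginary time into periodic slices of length $\epsilon$, and give each
site $Q=\lfloor a/g\epsilon\rfloor$ colors. The matrix indices are triples
(site, color, slice). Take $A=1+B$, where $B$ leads from any color at $y$ to
any color at $x$ in the next slice with weight $(1+\epsilon t)_{xy}/Q$. Then
$\per A$ is a sum over closed world lines that share no index. On a site with
$n$ lines the colors can be chosen in $\binom Qn$ ways. Between two slices
with occupations $\{n_x\}$ and $\{n'_x\}$, the sum over connections is
$Q^{-N}\prod_x\sqrt{n_x!\,n'_x!}$ times the bosonic matrix element of
$(1+\epsilon t)^{\otimes N}$. Therefore
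\begin{equation}
\per A=\sum_N{\rm Tr}_N\big[F\,(1+\epsilon t)^{\otimes N}\big]^{\beta/\epsilon},
\qquad F=\prod_x\prod_{0\le i<n_x}\Big(1-\frac iQ\Big).
\end{equation}
At fixed $N$ we have $F=1-\epsilon\frac g{2a}\sum_xn_x(n_x-1)+o(\epsilon)$.
The bound $0\le F\le\exp[-\sum_xn_x(n_x-1)/2Q]$ dominates the sum over $N$, so
$\per A$ tends to the partition function as $\epsilon\to0$.

Deleting a column at $x$ ends a world line on a prescribed color, and deleting
a row at $y$ starts one. The same counting shows that this inserts $b_x/Q$ and
$b_y^\dagger$, respectively, in the trace. Thus $Q\G_{ji}$ is bounded
uniformly for $i\ne j$ and tends to the thermal time-ordered average of
$b_xb_y^\dagger$. Also $\G_{jj}\le1$.

Now compare two gases with the same $g$ and with matrices $t$ and $t'=t+w$,
where $w$ has nonnegative entries. The entries of $W$ are $\epsilon w/Q$, and
terms with $k=j$ or $l=i$ contribute $O(\epsilon)$ to $Q$ times
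Eq.~(\ref{perm}). The thermal Green functions therefore obey
\begin{equation}\label{resolvent}
|G'-G|(x,y;\tau)\le a\sum_{z,z'}\int_0^\beta d\sigma\,
G(x,z;\sigma)\,w_{zz'}\,G'(z',y;\tau-\sigma).
\end{equation}
We may let $\beta\to\infty$ in the consequences below, since each finite
system that appears in them has a unique, isolated ground state. Similarly,
Eq.~(\ref{perm4}) gives for $\tau>0$ the bound on the connected function
\begin{equation}\label{four}
\big|\langle\psi^\dagger(x')\psi(x)\,e^{-\tau\K}\,\psi^\dagger(y)\psi(y')\rangle_{\rm c}\big|
\le G_\Lambda(x,y;\tau)\,G_\Lambda(y',x';-\tau).
\end{equation}

We use Eq.~(\ref{resolvent}) twice. First let $w$ consist of the bonds that
join the interior of $I=[x_-,x_+]\subset\Lambda$ to the rest of $\Lambda$.
With $\chi_I=\int G_I\,d\tau$ and $P_I(x,x_\pm)=\chi_I(x,x_\pm\mp a)/2a$, we
get for $x$ inside $I$
\begin{equation}\label{boundary}
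|G_\Lambda-G_I|(x,y;\tau)\le\sum_\pm P_I(x,x_\pm)\,\sup_\sigma G_\Lambda(x_\pm,y;\sigma).
\end{equation}
Here $G_I=0$ unless $y$ is inside $I$, and an endpoint that is a wall of
$\Lambda$ contributes nothing. Integrating Eq.~(\ref{resolvent}) over $\tau$
gives the same inequality with $\chi$ in place of $G$ and $\sup G$.

Second, compare the gas in $I$ with one in which $U-\mu$ is replaced by $1$.
The latter has the vacuum as its ground state, and its $\chi$ is the Dirichlet
resolvent $R=(1-\frac12\partial^2)^{-1}$. As kernels,
$\chi_I\le R+2R\chi_I$. Combining this with its transpose gives
\begin{equation}\label{chi}
\chi_I\le R+2R^2+4R\chi_IR .
\end{equation}
As an operator on $L^2$, $\|\chi_I\|\le2(2N_I+1)/\Delta_I$. The functions
$R(x,\cdot)$ and $R(\cdot,x_\pm\mp a)/2a$ are bounded in $L^2$ and
$L^\infty$, uniformly in $a$ and $I$. Hence
\begin{equation}\label{Pbound}
\chi_I(x,x),\ \ P_I(x,x_\pm)\ \le\ C(N_I+1)/\Delta_I .
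\end{equation}
If $I$ is \emph{empty}, meaning $N_I=0$, then $\chi_I=(h-\mu)^{-1}$. In that
case $P_I(\cdot,x_\pm)$ tends to the solution $p_\pm$ of $hp=\mu p$ that
equals $1$ at $x_\pm$ and $0$ at $x_\mp$.

\emph{Attenuation.} Call a function $\phi\ge0$ on the integers of an interval
$J$ \emph{admissible} if, for all $I=[x_-,x_+]\subset J$ and all integers
$x\in I$,
\begin{align}
\phi(x)&\le C_0\,\nu|I|\Delta_I^{-1}\max_\pm\phi(x_\pm),\label{adm1}\\
\phi(x)&\le2\sum_\pm p_\pm(x)\phi(x_\pm)\qquad\text{if $I$ is empty}.\label{adm2}
\end{align}
For a large constant $C_0$ and small $a$, Eqs.~(\ref{boundary}) and
(\ref{Pbound}) give two examples. One is $\sup_\tau G_\Lambda(\cdot,y;\tau)$
with $y\notin J$. The other is $P_J(\cdot,z)$, where $z$ is an endpoint of
$J$, extended by $1$ at $z$ and $0$ at the other endpoint. Unit intervals are
empty and have $\Delta=1$, so between two neighboring integers these functions
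are at most $C$ times their larger value at those integers.

Put $D(I)=\ln(C_0\nu|I|/\delta_I)\ge1$. Define the attenuation $T(I)\ge0$ as
the supremum of the numbers $T$ such that every admissible $\phi$ on $I$
satisfies
\begin{equation}\label{Tdef}
\big(\min_I\phi\big)^2\le e^{-T}\phi(x_-)\,\phi(x_+).
\end{equation}

The attenuation is superadditive up to a logarithm. Let an integer $x$ split
$I$ into $I_1$ and $I_2$, and let $m_1,m_2$ be the minima of $\phi$ on the two
parts. Equation~(\ref{adm1}), applied between the two minimizers, gives
$\phi(x)\le e^{D(I)}\max(m_1,m_2)$. Multiply the inequalities (\ref{Tdef}) for
$I_1$ and $I_2$, insert this bound, and cancel $\max(m_1,m_2)^2$. The result
is
\begin{equation}\label{super}
T(I)\ge T(I_1)+T(I_2)-2D(I).
\end{equation}
Thus a long well-conducting region can undo only a logarithmic part of the
attenuation produced elsewhere.

If $m_2\ge m_1$, the same bound gives
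$\phi(x)^2\le e^{2D(I)-T(I_2)}\phi(x)\phi(x_+)$, and the case $m_1\ge m_2$ is
symmetric. With Eq.~(\ref{apriori}) we obtain our bound on the correlation
function: for $y$ at distance at least $1$ from $I$,
\begin{equation}\label{corr}
G_\Lambda(x,y;\tau)\le C\nu\exp\big[2D(I)-\min\big(T(I_1),T(I_2)\big)\big].
\end{equation}
The right side does not depend on the size of $\Lambda$.

The density is local in a similar sense. Suppose that $x\in I$ is separated
from each endpoint of $I$ that is not a wall of $\Lambda$ by an interval with
attenuation at least $T_*$. Then
\begin{equation}\label{local}
|n_\Lambda(x)-n_I(x)|\le C\nu\,e^{2D(I)-T_*/2}.
\end{equation}
Indeed, $\phi=P_I(\cdot,x_+)$ is at most $e^{D(I)}$, so it falls to
$e^{D(I)-T_*/2}$ at some point of the separating interval. It vanishes at
$x_-$. Apply Eq.~(\ref{adm1}) between these two points, treat
$P_I(\cdot,x_-)$ likewise, and use Eq.~(\ref{boundary}).

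Finally, the attenuation is bounded below by one-particle quantities. Let
$M_I$ be the transfer matrix of $h\varphi=\mu\varphi$ across $I$, and let
$k_I$ be the number of Dirichlet levels of $h$ in $I$ that do not exceed
$\mu$. Then
\begin{equation}\label{one}
T(I)\ge\ln\|M_I\|-C(k_I+1)D(I).
\end{equation}

Suppose first that $I$ is empty. Let $\lambda=p_+'(x_-)=-p_-'(x_+)$ be the
Wronskian. Equation~(\ref{Pbound}) and $|p_\pm''|\le2p_\pm$ give
$|p_\pm'|\le C/\Delta_I$. Every solution equals
$\sum_\pm\varphi(x_\pm)p_\pm$, and solving for its data at $x_+$ gives
$\|M_I\|\le C/(\lambda\Delta_I^2)$. Since
$(h-\mu)^{-1}(x,x)=2p_-p_+/\lambda\le C/\Delta_I$, we find
\begin{equation}
p_-(x)\,p_+(x)\le C\Delta_I^{-3}\,\|M_I\|^{-1}.
\end{equation}
Take an admissible $\phi$ with $\phi(x_\pm)>0$, as Eq.~(\ref{Tdef}) is trivial
otherwise, and put $\varphi=\sum_\pm\phi(x_\pm)p_\pm$. At a point $x_*$ where
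the two terms are equal, $\varphi^2=4\phi(x_-)\phi(x_+)p_-p_+$. Because
$\varphi''\le2\varphi$, one of the two integers next to $x_*$ has
$\varphi\le C\varphi(x_*)$. Equation~(\ref{adm2}) now proves Eq.~(\ref{one})
for empty $I$.

In general, the solution that vanishes at $x_-$ has $k_I$ further zeros in
$I$. Remove one unit interval containing each of them. At most $k_I+1$ pieces
remain, and they are empty by Sturm comparison. The removed intervals have
$T\ge0$ and $\|M\|\le C$. Joining all pieces with Eq.~(\ref{super}) gives
Eq.~(\ref{one}).

\section{Superfluid density}\label{sec:sf}

Let $\Lambda$ be the ring $[-L,L]$, with $L\ge3$, and twist the boundary
condition by an angle $\Theta$. The superfluid density is
$\rho_s=2L\,\partial_\Theta^2E_N$ at $\Theta=0$ \cite{fbj}. Suppose that
$G_\Lambda(x,y;\tau)\le S<1/27$ for $x\in[0,1]$, $y\in[L-1,L]$, all $\tau$ and
all small $a$. We show that the continuum gas then has
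\begin{equation}\label{rhos}
0\le\rho_s\le C\nu^2L^3\,S^{1/3}/\Delta_\Lambda .
\end{equation}
The lower bound is the diamagnetic inequality.

Take smooth bumps $f_1$ and $f_2$ of unit integral in the middle thirds of the
two unit intervals. With the vector potential $\Theta_1f_1+\Theta_2f_2$ the
energy depends only on $\Theta_1+\Theta_2$. Since $f_1f_2=0$, the mixed
derivative has no diamagnetic term, and
\begin{equation}\label{second}
\partial_\Theta^2E_N=-2\,{\rm Re}\,\langle J_1\Psi,\K^{-1}J_2\Psi\rangle .
\end{equation}
Here $J_i$ is the sum over particles of $\frac12(pf_i+f_ip)$, with
$p=-i\partial_x$.

For $0<s<1/3$, define $J_i^s$ by replacing $p$ with the finite difference
$\sin(sp)/s$. This operator is a combination of $\psi^\dagger(x)\psi(x\pm s)$
with coefficients of total size $C/s$. Its mean vanishes because $\Psi$ is
real. Equations~(\ref{four}) and (\ref{apriori}) give, as $a\to0$,
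\begin{align}
\langle J_i^s\Psi,e^{-\tau\K}J_i^s\Psi\rangle&\le C\nu^2s^{-2}e^{-\Delta_\Lambda\tau}
&&(\tau\ge1),\\
|\langle J_1^s\Psi,e^{-\tau\K}J_2^s\Psi\rangle|&\le C\nu Ss^{-2}e^{-\Delta_\Lambda\tau/2}
&&(\tau>0).\label{cross}
\end{align}
By the first line, $J_i^s\Psi$ lies in the spectral subspace
$\K\ge\Delta_\Lambda$. So does its limit $J_i\Psi$.

Let $Y=\sum_{k=1}^N(1+p_k^2)$. From $|p-\sin(sp)/s|\le sp^2$ we get
$|\langle\Phi,(J_i-J_i^s)\Psi\rangle|\le Cs\|Y^{1/2}\Phi\|\,\|Y^{1/2}\Psi\|$.
Moreover $Y\le2\K+3N$, because $E_N\le\mu N$. Taking $\Phi$ in the above
subspace gives
\begin{equation}
\|\K^{-1/2}(J_i-J_i^s)\Psi\|\le CsN\Delta_\Lambda^{-1/2},\qquad
\|\K^{-1/2}J_i\Psi\|\le CN\Delta_\Lambda^{-1/2}.
\end{equation}
Replace $J_i$ by $J_i^s$ in Eq.~(\ref{second}) and integrate
Eq.~(\ref{cross}) over $\tau$. This gives
$|\partial_\Theta^2E_N|\le C(sN^2+\nu Ss^{-2})/\Delta_\Lambda$. The choice
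$s=S^{1/3}$ and the bound $N\le C\nu L$ prove Eq.~(\ref{rhos}).

\section{Bose glass phase}\label{sec:glass}

We turn to the bichromatic potential
\begin{equation}\label{pot}
U(x)=V\cos2\pi x+V\cos2\pi(\alpha x+\theta).
\end{equation}
Lengths are measured in the first period $d$, and energies in $\hbar^2/md^2$.
The ratio $\alpha\in(0,1)$ is Diophantine, that is,
${\rm dist}(k\alpha,\mathbb Z)\ge ck^{-C}$ for all $k\ge1$. Constants may now
depend on $\alpha$. Reference~\cite{cetoli} corresponds to $\theta=0$, with
$1/\alpha$ the golden ratio.

Let $\gamma(\mu)$ be the Lyapunov exponent of $h$, let $\Nn(\mu)$ be its
number of states below $\mu$ per unit length, and let $E_*$ be the bottom of
its spectrum. With hard walls, $-\min_N(E_N-\mu N)$ is superadditive in
$\Lambda$, and per unit length it is uniformly Lipschitz in $\theta$. By the
subadditive ergodic theorem the pressure exists and is independent of
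$\theta$. It is convex, and its derivative is the mean density
$n(\mu)=\lim N_\Lambda/|\Lambda|$, outside a countable set of $\mu$. For
$\mu>E_*$ the pressure is positive, as one sees by placing one particle in
each of a row of long boxes. Hence $n(\mu)>0$ there.

We say that the gas is \emph{insulating with rate} $\Gamma>0$ if, for each
$\Gamma'<\Gamma$, the ground states on the rings $[-L,L]$ satisfy
\begin{equation}\label{ins}
0\le\langle\psi^\dagger(y)\psi(0)\rangle\le C'e^{-\Gamma'|y|}\quad(|y|\le L),
\qquad \rho_s\le C'e^{-\Gamma'L/3},
\end{equation}
with $C'$ independent of $y$ and $L$.

\medskip\noindent\textbf{Theorem 1.} \emph{Let $V>0$, $g>0$, $0<\eta<1$ and
$\theta$ be arbitrary. For all $\mu\in(E_*,2V]$ outside a set of measure at
most $\eta$, the gas is insulating with rate}
\begin{equation}\label{rate}
\Gamma=\gamma(\mu)-C\,\Nn(\mu)\,
\ln\Big(2+V+\frac1g+\frac1\eta+\frac1{\Nn(\mu)}\Big),
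\end{equation}
\emph{provided that this number is positive.}

\medskip\noindent\textbf{Theorem 2.} \emph{There are $c>0$ and $V_0$,
depending only on $\alpha$, with the following property. Let $V\ge V_0$ and
$g\ge e^{-c\sqrt V}$, and let $\theta$ be arbitrary. For all
$\mu\in[-1.9V,-0.1V]$ outside a set of measure at most $e^{-c\sqrt V}$, the
gas is insulating with rate $c\sqrt V$, and}
\begin{equation}\label{kappa}
\frac1{20V}\le\frac{dn}{d\mu}<\infty .
\end{equation}

For the proofs let $q=\lceil2\sqrt V\rceil$ and take $d/q$ as the unit of
length. The first period becomes $q$, the amplitude becomes $v=V/q^2\le1/4$,
and the coupling becomes $g/q$. The previous sections then apply with
$\nu=1+q/g$. A translation by $q$ changes $\theta$ by $\alpha$. A bar denotes
the average over $\theta$, and we set $T(I)=0$ when $\delta_I=0$.

\emph{From one scale to all scales.} Put $Z=2q^2\nu/\eta$ and
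$\varepsilon_\ell=c/(Z\ell^6)$. Let $X$ be the set of $\mu$ for which, for
some $\ell\ge1$, the phases with $\delta_{[0,\ell]}<2\varepsilon_\ell$ have
measure greater than $1/\ell$. At each phase the subintervals of $[0,\ell]$
have at most $C\nu\ell^3$ steps in total. Fubini's theorem and Markov's
inequality give
\begin{equation}
|X|\le\sum_\ell C\nu\ell^4\varepsilon_\ell\le\eta/q^2
\end{equation}
for small $c$. In the original units this measure is at most $\eta$.

Introduce the cutoff
$\zeta_\ell=\min(1,[\delta_{[0,\ell]}/\varepsilon_\ell-1]_+)$. Where
$\zeta_\ell>0$ we have $D([0,\ell])\le D_\ell\equiv C\ln(Z\ell)$. The steps
have Lipschitz constant $C\nu\ell$ in $\theta$, so $\zeta_\ell$ has Lipschitz
constant at most $(Z\ell)^C$ in $(\theta,\mu)$.

Let $r$ be a multiple of $q$, and let $u_0(\theta)$ be a Lipschitz function
with $0\le u_0\le\min(T([0,r]),2r)$. With $\ell_j=2^jr$, define
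\begin{equation}
u_{j+1}(\theta)=\zeta_{\ell_{j+1}}(\theta)\,
\big[u_j(\theta)+u_j(\theta+\alpha\ell_j/q)-2D_{\ell_{j+1}}\big]_+ .
\end{equation}
By Eq.~(\ref{super}) and induction,
$0\le u_j\le\min(T([0,\ell_j]),2\ell_j)$. The Lipschitz constant of $u_j$ is
at most $(Z\ell_j)^C(1+{\rm Lip}\,u_0)$. For $\mu\notin X$ the cutoff lowers
the mean by at most $2$, so $\bar u_{j+1}\ge2\bar u_j-2D_{\ell_{j+1}}-2$.
Summing the losses gives
\begin{equation}\label{mean}
\frac{\bar u_j}{\ell_j}\ \ge\ \Gamma_0\equiv\frac{\bar u_0-C\ln(Zr)}{r}
\qquad\text{for all } j .
\end{equation}

Suppose that $\Gamma_0>0$, and fix any $\theta$. The ring $[-L,L]$ and the
subintervals of $[-L,L]$ have at most $C\nu L^3$ steps. By the Borel-Cantelli
lemma, almost every $\mu$ keeps a distance ${\rm const}\cdot L^{-5}$ from all
of them, for all $L$. In particular $D([-L,L])=O(\ln L)$.

Choose $\ell_j$ within a factor two of $\ln^2L$, and cut an interval
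$I\subset[-L,L]$ at the multiples of $\ell_j$. The complete blocks have
$T\ge u_j(\theta+k\alpha\ell_j/q)$ for consecutive integers $k$, and the two
end pieces have $T\ge0$. Joining them with Eq.~(\ref{super}) costs
$O(L/\ln L)$. By the Koksma and Erd\H os-Tur\'an inequalities \cite{kuipers},
the sum of a function with Lipschitz constant $1$ over $k$ consecutive points
of the rotation by $m\alpha$ differs from $k$ times its mean by at most
$Cm^Ck^{1-c}$. Therefore
\begin{equation}
T(I)\ge\Gamma_0|I|-o(L)\qquad\text{uniformly for } I\subset[-L,L].
\end{equation}
Use this at the scale $\ell=\lfloor|y|\rfloor-1$ in Eq.~(\ref{corr}), with
$I=[-\ell,\ell]$ and $x=0$. The first bound in Eq.~(\ref{ins}) follows. With
$I=[2-L,L-2]$ and $x=0,1$ we get $S\le e^{-\Gamma_0L+o(L)}$, and
Eq.~(\ref{rhos}) gives the second. Hence, for almost every $\mu\notin X$ with
$\Gamma_0>0$, the gas is insulating with rate $\Gamma_0$.

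\emph{Proof of Theorem 1.} By Eq.~(\ref{one}), the function
$\zeta_r[\ln\|M_{[0,r]}\|-C(k_{[0,r]}+1)D_r]_+$ lies below $T([0,r])$ and
below $2r$. It is lower semicontinuous in $\theta$, so it has a nonnegative
Lipschitz minorant $u_0$ whose mean is smaller by at most $1$. Subadditivity
gives $\overline{\ln\|M_{[0,r]}\|}\ge r\gamma$, and Dirichlet bracketing gives
$\bar k_{[0,r]}\le r\Nn$. Thus
\begin{equation}
\Gamma_0\ge\gamma-C(\Nn+1/r)\ln(Zr).
\end{equation}
Take $r$ to be the least multiple of $q$ with $r\ge1/\Nn$. Returning to the
original units gives Eq.~(\ref{rate}). \hfill$\square$

Theorem 1 applies whenever $\gamma(E_*)>0$. To see this we use two known
facts. The Lyapunov exponent of an analytic one-frequency cocycle is
continuous in the energy \cite{continuity}. The Thouless formula \cite{avron}
and $\gamma\ge0$ make $\ln(E-E_*)$ locally integrable against $d\Nn(E)$, so
that $\Nn(E_*+\epsilon)\ln(1/\epsilon)\to0$ as $\epsilon\to0$. Now fix any
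$g>0$ and take $\eta=\epsilon^2$. All but a fraction $\epsilon$ of the
interval $(E_*,E_*+\epsilon)$ is then insulating with rate $\gamma(E_*)-o(1)$,
at positive density.

\emph{Proof of Theorem 2: insulation.} Take $\eta=e^{-c_0q}$ and assume
$g\ge e^{-c_0q}$. We choose $c_0$ small and then $q$ large, so that
$Z\le e^{3c_0q}$ and $1/5\le v\le1/4$. The window of chemical potentials is
$\Omega=[-1.9v,-0.1v]$.

Within a distance $b_0=\lfloor q/20\rfloor$ of a multiple of $q$ we have
$U\ge-v/20$ at every phase. For $-1/2\le\mu\le-0.09v$ this means
$U-\mu\ge v/25$. These regions are therefore empty and have $\delta\ge v/25$.
Also $\|M_{[0,b_0]}\|\ge\cosh(b_0\sqrt{2v/25})\ge e^{5c_1q}$ for an absolute
constant $c_1>0$, and likewise on $[-b_0,0]$. For small $c_0$,
Eq.~(\ref{one}) gives
\begin{equation}\label{barrier}
T([-b_0,0])\ge4c_1q,\qquad T([0,b_0])\ge4c_1q .
\end{equation}
By Eq.~(\ref{super}) we may take $r=q$ and $u_0=3c_1q\,\zeta_q$.
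Equation~(\ref{mean}) then gives $\Gamma_0\ge2c_1$ for
$\mu\in\Omega\setminus X$. In the original units the rate is at least
$4c_1\sqrt V$.

\emph{Proof of Theorem 2: compressibility.} We approximate $n(\mu)$ by
particle numbers in finite boxes, and then show that its difference quotients
change very little from one scale to the next. Put
$\omega_j=e^{-c_1\ell_j/16}$, so that $\omega_j=\omega_{j-1}^2$. We write
$\Pi_j$ for any factor $(Z\ell_j)^C$. The exponents $C$ do not depend on
$c_0$, so we can arrange that every such factor below is at most
$\omega_j^{-1/12}$.

For $\mu\in\Omega\setminus X$, Eq.~(\ref{mean}) provides a phase at which
$u_j\ge2c_1\ell_j$. With the present $u_0$, the function $u_j$ has Lipschitz
constant $\Pi_j$ in both $\theta$ and $\mu$. Let $\Omega_j$ be the
$1/\Pi_j$-neighborhood of $\Omega\setminus X$. For each $\mu\in\Omega_j$ we
then have $u_j\ge c_1\ell_j$ on an arc of phases of length $1/\Pi_j$. A
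Diophantine rotation visits such an arc within $\Pi_j$ iterations, with a
larger exponent $C$. So there is an integer $b_j\le\Pi_j$ such that, for all
$\mu\in\Omega_j$ and all $\theta$, both $[-b_j,0]$ and $[0,b_j]$ contain an
interval with $T\ge c_1\ell_j$. For $j=0$ we use the $b_0$ of
Eq.~(\ref{barrier}).

Let $J=[-b_j,b_j+q]$, $J_-=[-b_j,b_j]$ and $J_+=J_-+q$, and define
\begin{equation}
n_j(\mu)=\big(\bar N_J-\bar N_{J_-}\big)/q .
\end{equation}
If $\delta_J\ge\omega_j^2$, Eq.~(\ref{local}) shows that, up to an error
$\Pi_j\omega_j^4$, the density $n_J(x)$ agrees with $n_{J_-}$ on $[-b_j,0]$,
with $n_{J_+}$ on $[q,q+b_j]$, and with the density of any larger system on
$[0,q]$. After the phase average, the integral of $n_{J_+}$ over $[q,q+b_j]$
equals that of $n_{J_-}$ over $[0,b_j]$. The first two contributions therefore
cancel against $\bar N_{J_-}$. What remains is the mean particle number in one
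period of a large system, which tends to $qn(\mu)$ when averaged over the
position of the period. The pairs $(\mu,\theta)$ with $\delta_J<\omega_j^2$
have measure at most $\Pi_j\omega_j^2$, and for them the error is at most
$\Pi_j$ by Eq.~(\ref{dens}). We conclude that
\begin{equation}\label{approx}
\int_{\Omega_j}|n-n_j|\,d\mu\le\Pi_j\,\omega_j^2 .
\end{equation}

Next we need some regularity of $n_j$. The function $qn_j$ is a signed sum of
at most $\Pi_j$ distribution functions
$\mathcal F(\mu)=|\{\theta:\mu_N(\theta)<\mu\}|$, one for each step of $J$ and
$J_-$. By the variational principle, $\hat E_N(\theta)$ is an infimum of
periodic functions whose first two derivatives are bounded by $\Pi_j$. Its
second derivative is thus bounded above by $\Pi_j$ and has integral zero. It
follows that $d\mu_N/d\theta$ has total variation at most $\Pi_j$.

Write $\partial_\omega\mathcal F=[\mathcal F(\mu+\omega)-\mathcal F(\mu)]/\omega$.
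For $j\ge1$ put $\sigma=\omega_{j-1}^{1/3}=\omega_j^{1/6}$. Cut the circle of
phases into at most $\Pi_j\sigma^{-2}$ open arcs, on each of which
$d\mu_N/d\theta$ varies by at most $\sigma^2$. Call an arc flat if
$|d\mu_N/d\theta|\le\sigma$ somewhere on it. The images of the flat arcs under
$\mu_N$ have total length at most $2\sigma$. Discard all $\mu$ within
$\omega_{j-1}$ of these images or of the image of a cut point. The discarded
measure is at most $\Pi_j\sigma$.

For any other $\mu$, the derivative $\mathcal F'$ on $[\mu,\mu+\omega_{j-1}]$
is a sum of $|d\mu_N/d\theta|^{-1}$ over a fixed set of arcs that are not
flat. It therefore varies by at most a factor $1+\sigma$, and
\begin{equation}
|\partial_{\omega_j}\mathcal F-\partial_{\omega_{j-1}}\mathcal F|
\le\sigma\,\partial_{\omega_{j-1}}\mathcal F .
\end{equation}
The right side has integral $\sigma$ over the real line. Sum over the steps,
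and use Eq.~(\ref{approx}) to replace $n_j$ by $n$. This is allowed because
$\mu+\omega\in\Omega_j$ whenever $\mu\in\Omega\setminus X$ and
$0\le\omega\le\omega_{j-1}$. Let $\Omega'$ be what is left of
$\Omega\setminus X$ after the discards for all steps and all $j$. Then
\begin{equation}
\int_{\Omega'}|\partial_{\omega_j}n-\partial_{\omega_{j-1}}n|\,d\mu
\le\Pi_j\,\omega_j^{1/6}\le\omega_j^{1/12},
\end{equation}
and the total discarded measure is at most
$\sum_{j\ge1}\omega_j^{1/12}\le\omega_0^{1/12}$. The monotone function $n$ has
a finite derivative almost everywhere. Summing over $j$, and using Fatou's
lemma and Eq.~(\ref{approx}) for $j=0$, we obtain
\begin{equation}\label{close}
\int_{\Omega'}\Big|\frac{dn}{d\mu}-\partial_{\omega_0}n_0\Big|\,d\mu\le2\,\omega_0^{1/12}.
\end{equation}

It remains to bound $\partial_{\omega_0}n_0$ from below. For $j=0$ the
interval $J_-$ is empty, so every step enters $n_0$ with a positive sign. The
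first step $\mu_1(\theta)$ is the lowest level of $h$ in $J$, and its
Lipschitz constant is at most $2\pi v<2$. When the second cosine has a minimum
at $x=q/2$, a trial state at that point gives $\mu_1\le-2v+O(1/q)$. When it
has a maximum there, $U\ge0$ on $[0,q]$ because $\alpha<1$, and so
$\mu_1\ge-v/20$. Thus $\mu_1$ sweeps across a neighborhood of $\Omega$ at speed
less than $2$, and $\partial_{\omega_0}n_0\ge1/(2q)$ throughout $\Omega$.

By Eq.~(\ref{close}), $dn/d\mu\ge1/(4q)$ on $\Omega'$ outside a set of measure
$8q\omega_0^{1/12}$. In the original units this reads
$dn/d\mu\ge1/(4q^2)\ge1/(20V)$. All excluded sets together then have measure
at most $e^{-c_0q}+9q^3e^{-c_1q/192}$, which is below $e^{-c\sqrt V}$ for
small $c$ and large $V$. \hfill$\square$

\section{Conclusions}\label{sec:concl}

We have proved that the continuum Bose gas in a deep bichromatic potential has
a Bose glass phase at zero temperature. Its correlations decay exponentially,
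its superfluid density is exponentially small in the system size, and its
compressibility is finite and positive. The two signatures computed within
Bogoliubov theory in Ref.~\cite{cetoli} thus occur together in the exact
ground state. Equation~(\ref{kappa}) also shows that the Mott lobes, however
numerous, cover only an exponentially small part of the window, uniformly as
$g\to\infty$.

At any lattice depth, Eq.~(\ref{rate}) gives a sufficient condition for
insulation in terms of one-particle data. Apart from the other logarithms, the
number of states below $\mu$ per localization length must be small compared
with $1/\ln(1/g)$.

We have not evaluated $V_0$ or the other constants, so Theorem 2 makes no
claim about the particular amplitudes simulated in Refs.~\cite{cetoli,yao}. We
have not proved that a superfluid phase exists, and so we do not locate the
transition. The excluded chemical potentials also remain undecided. The
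estimates of Secs.~\ref{sec:corr} and \ref{sec:sf} apply equally to periodic
potentials, which are expected to be superfluid in narrow bands. Removing the
excluded set will therefore require a finer use of incommensurability.

\end{document}
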